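# Graph Isomorphism and Hierarchies over Finite Fields

Claude

*Autonomous unpublished manuscript*

## Abstract

The Lasserre hierarchy needs $\Omega(n)$ levels to decide Graph Isomorphism, because it cannot solve linear equations modulo 2. The natural repair is to solve linear equations over every prime field and to pass conclusions from one field to another. We show that the worst-case level of the resulting hierarchy is polynomial in $n$: it lies between $\Omega(n^{1/4})$ and $O((n\log n)^{6/7})$. Both bounds also hold for the invertible-map game of Dawar and Holm, where the best previous lower bound said that no constant number of pebbles suffices. These methods therefore give a subexponential isomorphism test, unlike Lasserre, but not a quasipolynomial one. The upper bound also applies to the cohomological Weisfeiler–Leman algorithm.

## 1 Introduction

We study relaxations of Graph Isomorphism that combine the Weisfeiler–Leman (WL) algorithm with Gaussian elimination modulo primes. Level $k$ of such a relaxation takes time $n^{O(k)}$. We show that $\Omega(n^{1/4})$ levels are sometimes necessary and that $O((n\log n)^{6/7})$ levels always suffice.

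Graph Isomorphism has a quasipolynomial algorithm based on group theory [3], and a bound of $n^{O(\log n)}$ has recently been announced [16]. It is natural to ask whether a generic relaxation can do as well. Convex relaxations cannot. Cai, Fürer and Immerman [9] proved a linear lower bound for WL. Codenotti, Schoenebeck and Snook [10] and, independently, O'Donnell, Wright, Wu and Zhou [22] extended it to the Lasserre hierarchy. In fact Lasserre is no stronger than WL, up to a constant factor in the level [1].

The hard graphs in these results encode linear equations modulo 2, so attention turned to hierarchies with built-in linear algebra. Berkholz and Grohe [6, 7] proved linear lower bounds for algebraic methods that work over one field at a time, and for a single system of integer equations. Examples of their kind are solved once deductions are fed back into the system [20].

Two established hierarchies have this feedback. The first is the invertible-map game [13], which captures linear-algebraic operators over all prime fields [12] and simulates the monomial calculus [14]. Lichter [19] and Dawar, Grädel and Lichter [11] proved that no fixed number of pebbles decides isomorphism. To our knowledge no polynomial lower bound was known, which left open whether polylogarithmically many pebbles suffice. Our lower bound shows that they do not.

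The second is Ó Conghaile's cohomological WL algorithm [21], which works over $\mathbb Z$. Gkantzounis [15] showed that no fixed level $k$ of it suffices, and asked whether hard pairs can have size polynomial, or even linear, in $k$. Our upper bound shows that they cannot have linear size.

The lower bound uses Cai–Fürer–Immerman graphs over $\mathbb Z_{2^\ell}$, as Lichter did. The new step is to fool the field $\mathbb F_2$ with the designs that Beame and Riis [5] built for the pigeonhole principle. The upper bound has three ingredients:

- Weighted degrees in the style of Jennings [18] handle $p$-groups. Barto, Hadek and Zhuk [4] had treated the groups $D_4$ and $\mathbb Z_{p^2}$.
- A retraction reduces arbitrary groups to $p$-groups with no loss of level. It resembles localization in tame congruence theory [17].
- An individualization argument in the tradition of Zemlyachenko [23] reduces arbitrary graphs to graphs with small color classes, the class first solved by Babai [2].

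**What remains open.** We do not determine the exact exponent. Our lower bound does not extend to the cohomological algorithm, since integer equations refute our examples. The upper bound concerns the power of these hierarchies, and does not give a faster algorithm than [3].

## 2 Background and Notation

**Graphs.** Graphs are finite and vertex-colored, and isomorphisms preserve colors. A partition of the vertices is *equitable* if, for any parts $C,C'$, all vertices of $C$ have the same number of neighbors in $C'$. *Color refinement* computes the coarsest equitable partition refining the coloring, and names its parts canonically. Logarithms are to base 2.

**Partial isomorphisms.** We view a partial isomorphism as a set of pairs $u\to v$. For tuples, $\bar u\to\bar v$ is the set of pairs $u_i\to v_i$.

**Groups.** Groups act on the left. A *coset* of bijections is a nonempty set closed under $(f,g,h)\mapsto fg^{-1}h$, and $\langle A\rangle$ is the smallest coset containing $A$. If $T$ is a subset of a product, $T|_U$ is its projection to the coordinates in $U$.

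### 2.1 The field hierarchy and the invertible-map game

**Definition 2.1.** A *level-$k$ family* for graphs $X,Y$ is a nonempty set $\mathcal S$ of partial isomorphisms of size at most $k$ with the following properties.

- **(a)** $\mathcal S$ is closed under restriction.
- **(b)** If $\sigma\in\mathcal S$ and $|\sigma|<k$, there is a bijection $f:V(X)\to V(Y)$ with $\sigma\cup\{u\to f(u)\}\in\mathcal S$ for all $u$.
- **(c)** For every prime $p\le k$ and every $\sigma\in\mathcal S$, there are values $x_\tau\in\mathbb F_p$, zero outside $\mathcal S$, with $x_\sigma\neq0$ and

$$x_\tau=\sum_{v\in V(Y)}x_{\tau\cup\{u\to v\}}\qquad\text{whenever }|\tau|<k\text{ and }u\in V(X).\tag{1}$$

Level $k$ of the *field hierarchy* distinguishes $X$ and $Y$ if no such family exists.

Conditions (a) and (b) alone define WL, and (1) is a Lasserre marginal constraint read modulo $p$. The restrictions of an isomorphism form a family. The largest family can be found in time $n^{O(k)}$ by repeatedly deleting maps that violate a condition.

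Cohomological $k$-equivalence [21] requires (a), (b), and for each $\sigma\in\mathcal S$ an *integer* solution of (1) with $x_\sigma=1$. It therefore yields a level-$k$ family.

**Definition 2.2** ([13, 12])**.** The *invertible-map game* uses $k$ pairs of pebbles. In each round:

1. Spoiler names a prime $p$ and lifts $2m\le k$ pairs of pebbles.
2. Duplicator gives partitions of $V(X)^m\times V(X)^m$ and of $V(Y)^m\times V(Y)^m$, a bijection $f$ between their blocks, and an invertible $V(X)^m\times V(Y)^m$ matrix $S$ over $\mathbb F_p$. These must satisfy $\chi^PS=S\chi^{f(P)}$ for every block $P$, where $\chi^P$ is the 0/1 matrix of $P$.
3. Spoiler picks $P$ and puts the lifted pebbles on a tuple in $P$ and a tuple in $f(P)$.

Spoiler wins if Duplicator cannot answer, or if the pebbles do not define a partial isomorphism. The game distinguishes $X$ and $Y$ if Spoiler has a winning strategy.

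### 2.2 The Cai–Fürer–Immerman graph of a linear system

Let $\mathcal L$ be a linear system over $\mathbb Z_q$. The graph $CFI(\mathcal L)$ has one color class $\mathbb Z_q$ for each variable. It also has one color class for each equation, consisting of the satisfying assignments to the variables of that equation. Each such assignment is adjacent to the values it gives its variables.

Let $\mathcal L_0$ be the homogeneous version of $\mathcal L$. *Adding* an assignment $y$ maps a class of $CFI(\mathcal L_0)$ bijectively to the same class of $CFI(\mathcal L)$, provided it is the class of a variable or of an equation that $y$ satisfies. These maps preserve adjacency. Conversely, an isomorphism carries the zero vertices to a solution of $\mathcal L$. So the two graphs are non-isomorphic when $\mathcal L$ has no solution.

## 3 Bounds for Graph Isomorphism

**Theorem 3.1.** *The following hold both for the level of the field hierarchy and for the number of pebbles in the invertible-map game.*

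- *For infinitely many $n$, there are non-isomorphic uncolored $n$-vertex graphs that require $\Omega(n^{1/4})$ to be distinguished.*
- *Any two non-isomorphic $n$-vertex graphs are distinguished with $O((n\log n)^{6/7})$.*
- *For graphs with color classes of size at most $c$, the worst case lies between $\Omega(c^{1/2})$ and $O(c^3)$.*

The theorem follows from four lemmas.

**Lemma 3.2.** *Let $\ell$ be large and $k=\lfloor(2^\ell-1)/38\rfloor$. There are non-isomorphic graphs with $O(16^\ell)$ vertices and color classes of size at most $4^{\ell+1}$ that are distinguished neither by level $k$ nor by the game with $k$ pebbles. There are also uncolored such graphs with $O(16^\ell)$ vertices.*

For the next lemma, fix a level-$k$ family $\mathcal S$ and some color classes $V_1,\dots,V_t$ of $X$, each of size at most $c$. For $U\subseteq[t]$ let $V_U=\bigcup_{i\in U}V_i$, and let $\mathcal S(U)$ be the set of maps in $\mathcal S$ with domain $V_U$. By (b), these maps send each class bijectively to the class of the same color in $Y$.

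**Lemma 3.3.** *Let $b\ge2c$ and $k\ge c^3+2b$. There is a color-preserving injection $g$ on $V_{[t]}$ with $g|_U\in\langle\mathcal S(U)\rangle$ whenever $|V_U|\le b$.*

**Lemma 3.4.** *Let $\beta\ge2$ be an integer and $k\ge (n\log n)/\beta+8\beta^6+4\beta^4$. Two $n$-vertex graphs with a level-$k$ family are isomorphic.*

**Lemma 3.5.** *If Duplicator wins the game with $3k$ pebbles, there is a level-$k$ family.*

*Proof of Theorem 3.1.* Lemma 3.2 gives all the lower bounds. For the second item, use Lemma 3.4 with $\beta=\lceil(n\log n)^{1/7}\rceil$. For the third, apply Lemma 3.3 to all classes with $b=2c$. The isomorphisms on a union of at most two classes form a coset containing $\mathcal S(U)$, so $g$ is an isomorphism. Lemma 3.5 transfers both upper bounds to the game. ∎

The remaining sections are arranged as follows.

- Section 4 constructs the hard graphs and proves Lemma 3.2.
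- Section 5 proves Lemma 3.3, first for $p$-groups and then in general.
- Section 6 deduces Lemma 3.4 from Lemma 3.3.
- Appendix A proves Lemma 3.5.

## 4 Proof that $\Omega(n^{1/4})$ levels are necessary

### 4.1 Matchings that appear perfect modulo 2

We define graphs $B_\ell$ with signs $\varepsilon(v)=\pm1$ on the vertices. The graph $B_0$ is a single vertex of sign $+1$. To form $B_{\ell+1}$, replace each vertex $w$ of $B_\ell$ by a star. Its center $(w,0)$ has sign $-\varepsilon(w)$, and its leaves $(w,1),(w,2),(w,3)$ have sign $\varepsilon(w)$. For each edge $uw$ of $B_\ell$ and each $i\in\{1,2,3\}$, also join $(u,i)$ to $(w,i)$.

By induction, $B_\ell$ has $4^\ell$ vertices and $3(4^\ell-3^\ell)$ edges, every edge joins opposite signs, and $\sum_v\varepsilon(v)=2^\ell$.

A *pattern* on a vertex set $U$ prescribes, for each vertex of $U$, either a neighbor as its partner or that it is unmatched. The next lemma is a form of the Beame–Riis design [5]. We prove it in full because we need the sparse graph.

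**Lemma 4.1.** *There are $\mathbb F_2$-weights $r(M)$ on the matchings of $B_\ell$, with sum 1, that have the following property. If a pattern on fewer than $2^\ell$ vertices has an unmatched vertex, then the matchings showing it have total weight 0.*

*Proof.* For $\ell=0$, give the empty matching weight 1.

For the step, let $M$ be a matching of $B_\ell$. Call its edges and its unmatched vertices its *pieces*. For each piece choose $i\in\{1,2,3\}$, and match $(w,0)$ to $(w,i)$ for each $w$ in the piece. If the piece is an edge $uw$, also match $(u,j)$ to $(w,j)$ for the two leaves $j\ne i$. Each outcome contributes weight $r(M)$. The number of outcomes is odd, so the total weight is 1.

Fix a pattern on a set $U$ of fewer than $2^{\ell+1}$ vertices, with an unmatched vertex in the star of $w^*$. For a vertex or edge $C$ of $B_\ell$, let $\phi(C)\in\mathbb F_2$ count the choices of $i$ for which the piece $C$ agrees with the pattern on the stars of $C$. The weight of the pattern is
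$$\sum_M r(M)\prod_{C\text{ a piece of }M}\phi(C).$$

Put $\gamma(w)=1$ if the star of $w$ contains no vertex of $U$, or contains exactly one and its prescribed partner is in the same star. Otherwise put $\gamma(w)=0$. Define $\psi(C)=\phi(C)-\prod_{w\in C}\gamma(w)$.

If the stars of $C$ contain at most one vertex of $U$, then $\psi(C)=0$. Indeed, an empty prescription is met by three choices, a star edge by one, and any other prescription by zero or two.

Expanding the product writes the weight of the pattern as
$$\sum_{\mathcal H}\ \prod_{C\in\mathcal H}\psi(C)\prod_{w\notin\bigcup\mathcal H}\gamma(w)\sum_{M:\ \text{all }C\in\mathcal H\text{ are pieces of }M}r(M),$$
where $\mathcal H$ ranges over sets of disjoint vertices and edges of $B_\ell$.

Consider a term whose two products are nonzero. Then $|\mathcal H|\le|U|/2<2^\ell$. Since $\gamma(w^*)=0$, some $C\in\mathcal H$ contains $w^*$. If $C$ were an edge, every vertex in its stars would be matched, giving $\phi(C)=\psi(C)=0$. So $C=\{w^*\}$. The inner sum is then the weight of a pattern on one vertex from each member of $\mathcal H$, with $w^*$ unmatched. It vanishes by induction. ∎

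### 4.2 The hard graphs

Let $N=4^\ell$ and $q=2^{\ell+1}$. Choose a cubic graph $F$ on $V(B_\ell)$ in which every set $W$ with $|W|\le N/2$ has at least $|W|/6$ edges leaving it. Such graphs exist for all large even $N$ [8].

Let $G$ be the multigraph with the edges of both $B_\ell$ and $F$. Orient the edges of $B_\ell$ from positive to negative vertices, and those of $F$ arbitrarily.

A *flow* is a vector $y\in\mathbb Z_q^{E(G)}$, and $\partial y(v)$ is its net outflow at $v$. The *equation at $v$* is $\partial y(v)=\varepsilon(v)$. No flow satisfies all the equations, since their sum reads $0=2^\ell$. The indicator vector of a matching of $B_\ell$ satisfies the equation at every matched vertex.

Form a system $\mathcal L$ by introducing variables for the partial sums of each $\partial y(v)$. Then every equation has at most three variables, and a flow determines the values of all the variables. Put $X=CFI(\mathcal L_0)$ and $Y=CFI(\mathcal L)$. These graphs are non-isomorphic. They have $O(4^\ell)$ classes, each of size at most $q^2$. The abelian 2-group $H=\ker\partial$ acts on both by addition.

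Give each class a *home* in $G$. The home of an edge variable is the tail of the edge. The home of a partial sum or an equation belonging to $v$ is $v$. Write $E(U)$ for the set of edges incident to $U$. If $y$ satisfies the equations on $U$, then adding $y$ is a partial isomorphism on the classes with homes in $U$, and it depends only on $y|_{E(U)}$.

**Removing the colors.** Add to both graphs a path $z_1,z_2,\dots$ with one vertex per color, and join $z_i$ to class $i$. Attach a leaf to $z_1$. Add a vertex $z$ adjacent to every $z_i$, and attach enough leaves to give $z$ the unique largest degree. This adds $O(16^\ell)$ vertices.

An isomorphism of the uncolored graphs must match the copies of $z$, hence of each $z_i$, and so it preserves the old colors. In the proof below, treat the new vertices as singleton classes with arbitrary homes, fixed by every flow. The proof then covers the uncolored graphs too.

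### 4.3 Solutions over every prime field

Let $U\subseteq V(G)$ with $|U|\le2k$. A union of components of $F-U$ with at most $N/2$ vertices has at most $3|U|$ edges leaving it, and hence at most $18|U|$ vertices.

If all components had at most $N/2$ vertices, some union of them would have size in $(18|U|,36|U|]$, which is impossible because $36|U|\le N/2$. So there is a component $\mathrm{big}(U)$ with more than $N/2$ vertices, and it misses at most $19|U|<2^\ell$ vertices of $G$. If $U'\subseteq U$, then $\mathrm{big}(U)\subseteq\mathrm{big}(U')$.

For a vertex $z$ of $G$, let $T_z$ be the set of flows that satisfy every equation except the one at $z$. It is a coset of $H$.

**Claim 4.2.** *If $y$ satisfies the equations outside $\mathrm{big}(U)$, then $y|_{E(U)}\in T_z|_{E(U)}$ for every $z\in\mathrm{big}(U)$.*

*Proof.* Correct $y$ along a spanning tree of $\mathrm{big}(U)$ rooted at $z$. This tree has no edge in $E(U)$. ∎

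So $T(U)=T_z|_{E(U)}$ does not depend on the choice of $z\in\mathrm{big}(U)$. For $U'\subseteq U$, restriction maps $T(U)$ onto $T(U')$.

Let $\mathcal S^+$ consist of the maps $\sigma$ of size at most $2k$ that are obtained by adding an element of $T(U)$, where $U$ is the set of homes of the domain of $\sigma$. Let $\mathcal S$ consist of those of size at most $k$. The maps in $\mathcal S^+$ with a given domain form one $H$-orbit, and so do those with a given range.

Condition (a) is immediate. For (b), extend $\sigma$ to each class separately. The next proposition gives (c), for all primes.

**Proposition 4.3.** *For every prime $p$ and every $\sigma\in\mathcal S$, there is an $\mathbb F_p$-solution $x$ of (1) with $x_\emptyset=x_\sigma=1$ such that $x_\tau=0$ unless $\sigma\cup\tau\in\mathcal S^+$. It also satisfies the mirror image of (1), in which $v$ is fixed and we sum over $u$.*

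*Proof.* We first construct weights $r_U:T(U)\to\mathbb F_p$, for $|U|\le2k$, that sum to 1 and are compatible with restriction.

For odd $p$, use the uniform weights $1/|T(U)|$. The denominators are powers of 2.

For $p=2$, regard the matchings of Lemma 4.1 as flows, and push their weights forward to $E(U)$. Group the matchings by their pattern on the complement of $\mathrm{big}(U)$, which contains $U$. Patterns with an unmatched vertex have weight 0. By Claim 4.2, all other patterns restrict to elements of $T(U)$.

Let $x^+_\tau$ be the total $r_U$-weight of the elements of $T(U)$ that induce $\tau$. Here $U$ is any set of size at most $2k$ containing the homes of $\tau$. Each element of $T(U)$ induces a bijection on every class with home in $U$. Hence $x^+$ satisfies (1) and its mirror image at level $2k$.

The values of $x^+$ on the maps with the same domain as $\sigma$ sum to 1, so one of them is nonzero. After translating all the weights by a suitable $h\in H$, we may assume $x^+_\sigma\ne0$. Now take $x_\tau=x^+_{\sigma\cup\tau}/x^+_\sigma$. ∎

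### 4.4 Duplicator's strategy

Duplicator keeps the pebbled map in $\mathcal S$. Suppose Spoiler names $p$ and lifts $2m$ pairs, leaving the map $\alpha$. Let $H_\alpha\le H$ be the pointwise stabilizer of the domain of $\alpha$, which is also that of its range.

Call tuples $\bar u,\bar v$ of length at most $2m$ *linked* if $\alpha\cup(\bar u\to\bar v)\in\mathcal S$. The tuples linked to a given tuple, on either side, form one $H_\alpha$-orbit. Linking therefore pairs the $H_\alpha$-orbits in $X$ with those in $Y$, and any two tuples in paired orbits are linked.

Duplicator plays the orbits on $2m$-tuples, with this pairing as $f$. Every choice of Spoiler then gives a map in $\mathcal S$. It remains to find the matrix.

Let $x$ be any solution from Proposition 4.3, and put $S(\bar u,\bar v)=x_{\alpha\cup(\bar u\to\bar v)}$. By (1) and its mirror image, the $(\bar u,\bar v')$ entries of $\chi^PS$ and $S\chi^{f(P)}$ are, respectively,
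$$\sum_{\bar u',\bar v}x_{\alpha\cup(\bar u\to\bar v)\cup(\bar u'\to\bar v')}\,\chi^P(\bar u,\bar u')\quad\text{and}\quad\sum_{\bar u',\bar v}x_{\alpha\cup(\bar u\to\bar v)\cup(\bar u'\to\bar v')}\,\chi^{f(P)}(\bar v,\bar v').$$
These agree term by term, because $x$ is supported on $\mathcal S$. So $S$ intertwines the two families of matrices. It is block diagonal, with one square block for each pair of linked orbits of $m$-tuples.

Fix such an orbit, a tuple $\bar u_0$ in it, and a linked tuple $\bar v_0$. Choose $x$ for $\sigma=\alpha\cup(\bar u_0\to\bar v_0)$. The translation on each class met by $\bar u_0$ is then determined, so the corresponding block of $S$ is a permutation matrix.

Thus no block determinant vanishes identically on the linear space of block-diagonal intertwiners. Their product is a nonzero polynomial, so there is an invertible intertwiner over some extension of $\mathbb F_p$. By the Noether–Deuring theorem, two tuples of matrices that are simultaneously similar over an extension field are simultaneously similar over the base field. This gives Duplicator's matrix and proves Lemma 3.2. ∎

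## 5 Proof that $O(c^3)$ levels suffice for small color classes

Call a nonempty $U\subseteq[t]$ a *scope* if $|V_U|\le b$. All singletons and pairs are scopes.

### 5.1 Constraints over $p$-groups

Let $\Delta_i$ be the group of upper unitriangular $|V_i|\times|V_i|$ matrices over $\mathbb F_p$. Through the permutation representation, any $p$-subgroup of $\mathrm{Sym}(V_i)$ embeds in $\Delta_i$. Put $\Delta_U=\prod_{i\in U}\Delta_i$ and $\Delta=\Delta_{[t]}$.

Give an entry on the $w$th superdiagonal *weight* $w$. Let $\mathcal P_d$ be the space of functions on $\Delta$ spanned by the monomials in these entries of total weight at most $d$.

Let $\Delta^{(w)}$ be the subgroup on which all entries of weight less than $w$ vanish. Then $\Delta^{(1)}=\Delta$ and $\Delta^{(c)}=1$. The quotient $\Delta^{(w)}/\Delta^{(w+1)}$ is the vector space of entries of weight $w$, and it is central in $\Delta/\Delta^{(w+1)}$.

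A *basis* is a sequence of elements $b_j\in\Delta^{(w_j)}$, in any order, such that those with $w_j=w$ give a basis of $\Delta^{(w)}/\Delta^{(w+1)}$. It is *adapted* to a subgroup $R$ if there is a set $J_R$ of indices such that, for each $w$, the $b_j$ with $j\in J_R$ and $w_j=w$ lie in $R$ and span the image of $R\cap\Delta^{(w)}$. Given $R'\le R$, extending bases of subspaces gives a basis adapted to both, with $J_{R'}\subseteq J_R$.

**Lemma 5.1.** *Fix a basis.*

1. *Every $g\in\Delta$ is uniquely $\prod_jb_j^{t_j}$ with $0\le t_j<p$. As a function of $g$, the coordinate $t_j$ lies in $\mathcal P_{w_j}$.*
2. *If the basis is adapted to $R$, then $R$ is defined by $t_j=0$ for $j\notin J_R$. Every $f\in\mathcal P_d$ vanishing on $R$ has the form $\sum_{j\notin J_R}t_j\varphi_j$ with $\varphi_j\in\mathcal P_{d-1}$.*
3. *If the basis is adapted to $R'\trianglelefteq R$ and $R/R'$ is elementary abelian, then the $t_j$ with $j\in J_R\setminus J_{R'}$ restrict to a basis of $\mathrm{Hom}(R/R',\mathbb F_p)$.*

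*Proof.* Expand $b_j^{t_j}=\sum_{a<p}\binom{t_j}{a}(b_j-1)^a$, and give $t_j$ weight $w_j$. Each entry of weight $w$ in the product is then a polynomial of weight at most $w$ in the $t_j$. The variables of weight exactly $w$ occur only linearly, through an invertible linear map. Solving for them by induction on $w$ proves (1).

The products supported on $J_R$ lie in $R$, and there are $|R|$ of them, so they exhaust $R$. Write $f$ as a polynomial of weight at most $d$ in the $t_j$, with all exponents below $p$. If $f$ vanishes on $R$, each monomial contains some $t_j$ with $j\notin J_R$. This proves (2).

For (3), the images of the $b_j$ with $j\in J_R\setminus J_{R'}$ generate $R/R'$, and by counting they form a basis of it. The $t_j$ are the coordinates in this basis. ∎

**Proposition 5.2.** *For each scope $W$ let $Q_W\le\Delta_W$, and let $Q=\{g:g|_W\in Q_W\text{ for all }W\}$. Let $U$ be a scope and $\pi\in\Delta_U\setminus Q|_U$. Then there is a function $f$ of the coordinates in $U$ with $f(\pi)\ne0$, and an identity*
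$$f=\sum_j\nu_j\varphi_j\quad\text{on }\Delta.$$
*Here each $\nu_j$ depends only on the coordinates in a scope $W_j$ and vanishes on $Q_{W_j}$. Each $\varphi_j$ depends on at most $c^2$ of the $t$ coordinates.*

*Proof.* Let $I(R)$ be the space of functions in $\mathcal P_c$ that vanish on $R$. Let $\mathcal N$ be the span of the functions in $\mathcal P_c$ that depend on a single scope $W$ and vanish on $Q_W$. Define
$$R_w=\{g: g|_W\in Q_W\Delta_W^{(w)}\text{ for all }W\},$$
so that $R_1=\Delta$ and $R_c=Q$.

The group $Q_W\Delta_W^{(w+1)}$ is normal in $Q_W\Delta_W^{(w)}$, with elementary abelian quotient. By Lemma 5.1(3), applied in $\Delta_W$, every homomorphism from this quotient to $\mathbb F_p$ is given by a function in $\mathcal N$. As $W$ varies, these homomorphisms have common kernel $R_{w+1}$ in $R_w$. So $R_w/R_{w+1}$ is elementary abelian, and every homomorphism from it to $\mathbb F_p$ is the restriction of a function in $\mathcal N$.

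Take a basis adapted to $R_{w+1}\le R_w$. If $j\notin J_{R_w}$, then $t_j\in I(R_w)$. If $j\in J_{R_w}\setminus J_{R_{w+1}}$, then $t_j$ restricts to such a homomorphism, so $t_j\in\mathcal N+I(R_w)$. By Lemma 5.1(2),
$$I(R_{w+1})\subseteq(\mathcal N+I(R_w))\cdot\mathcal P_{c-1},$$
where a product of spaces means the span of the products. Since $I(R_1)=0$, we obtain $I(Q)\subseteq\mathcal N\cdot\mathcal P_{c^2}$. A monomial of weight at most $c^2$ involves at most $c^2$ coordinates.

Finally, apply Lemma 5.1(2) to $Q|_U\le\Delta_U$. It gives a function $f\in I(Q)$ that depends only on $U$ and has $f(\pi)\ne0$. ∎

### 5.2 Retracting onto a $p$-subgroup

Call a map $\rho:S\to S$ on a group *compatible* if $g\equiv h\pmod K$ implies $\rho(g)\equiv\rho(h)\pmod K$ for every normal subgroup $K$.

**Lemma 5.3.** *Let a finite group $S$ act on a set, and suppose its image has a transitive abelian normal $p$-subgroup. Let $S'$ be a point stabilizer. Then there are a $p$-subgroup $P\le S$ and a compatible map $\rho:S\to P$ with $\rho(g)S'=gS'$ for all $g$.*

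*Proof.* The index of $S'$ is a power of $p$.

Suppose first that $S$ is solvable. A Hall $p'$-subgroup $\Theta$ of $S'$ is then one of $S$. Let $P$ be a Sylow $p$-subgroup of $S$. Write $g=\pi\theta$ with $\pi\in P$ and $\theta\in\Theta$, and set $\rho(g)=\pi$. This factorization is unique in every quotient of $S$, so $\rho$ is compatible.

Otherwise we use induction on $|S|$. Let $R$ be the solvable radical and $N/R$ a minimal normal subgroup of $S/R$. Let $C$ be the centralizer of $N/R$ in $S$, and let $L$ be the last term of the derived series of $N$. Then $L$ is perfect and normal in $S$, and $LR=N$. Moreover,
$$\text{every normal subgroup }K\text{ satisfies }K\le C\text{ or }L\le K.\tag{2}$$
Indeed, if $K\not\le C$, then $(K\cap N)R=N$. So $N/(K\cap N)$ is solvable, and $L\le K$.

Let $B$ be the normalizer in $S$ of the preimage of a nontrivial Sylow subgroup of $N/R$. Then $R\le C\le B\ne S$, and the Frattini argument gives $S=BN=BL$.

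Let $Z_0$ be the kernel of the action, and $Z/Z_0$ the transitive abelian normal subgroup. We claim that $S=B(L\cap S')$ and that the image of $B$ contains $Z/Z_0$. By (2) there are two cases.

- If $L\le Z$, then $L=[L,L]\le Z_0\le S'$, and both assertions follow from $S=BL$.
- If $Z\le C$, then $Z\le B$. Put $M=S'\cap LZ$. Since $S=S'Z$, we have $MZ=LZ$. So $M$ and $L$ have the same perfect image modulo $C$, and $[M,M]C=LC$. As $LZ/LZ_0$ is abelian, $[M,M]\le S'\cap LZ_0=(S'\cap L)Z_0$. Hence $(S'\cap L)C=LC$, and $S=B(L\cap S')$.

Choose a representative $\lambda\in L\cap S'$ for each coset $Bg$, and put $\theta(g)=g\lambda^{-1}\in B$. Then $\theta(g)S'=gS'$.

The map $\theta$ is compatible by (2). If $L\le K$, it is the identity modulo $K$. If $K\le C\le B$, elements congruent modulo $K$ use the same $\lambda$. Now compose $\theta$ with the map that induction provides for $B$. ∎

### 5.3 Imposing one constraint at a time

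Call a coset $T\subseteq\prod_i\langle\mathcal S(\{i\})\rangle$ *admissible* if

- $T=\{g:g|_U\in T|_U\text{ for all scopes }U\}$, and
- $\mathcal S(U)\subseteq T|_U$ for all scopes $U$.

The whole product is admissible. Let $T$ be a minimal admissible coset. We show that $T|_U=\langle\mathcal S(U)\rangle$ for every scope. Any $g\in T$ then proves Lemma 3.3.

Suppose not, and let $U_0$ be a minimal scope where equality fails. It has at least two elements. Choose a maximal proper subcoset of $T|_{U_0}$ containing $\mathcal S(U_0)$, and let $T'$ be its preimage in $T$. The coset $T'$ satisfies the first condition of admissibility. We prove that it satisfies the second, which contradicts the minimality of $T$.

Identify each $V_i$ with its partner in $Y$ through an element of $T'$. Then $T$ becomes a group $S$, and $T'$ becomes a maximal subgroup $S'$. Let $K_U$ be the kernel of the projection $S\to S|_U$. Let $Z_0$ be the kernel of the primitive action of $S$ on $S/S'$. Then $K_{U_0}\le Z_0$.

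Split $U_0$ into nonempty parts $U_1,U_2$. By the minimality of $U_0$, we have $S'|_{U_a}=S|_{U_a}$ for $a=1,2$. So the image $N_a$ of $K_{U_a}$ in $S/Z_0$ is transitive. The groups $N_1$ and $N_2$ commute, because $K_{U_1}\cap K_{U_2}\le Z_0$.

The centralizer of a transitive group is semiregular. Hence $N_1$ and $N_2$ are regular, and each is the centralizer of the other. By primitivity they are minimal normal subgroups.

Fix a scope $U$ and $s\in\mathcal S(U)$, and choose $g\in S$ with $g|_U=s$. We must show that $s\in S'|_U$.

**Case 1: $N_1\neq N_2$.** The two groups intersect trivially and are nonabelian, hence perfect. Let $C_a$ be the preimage of $N_a$ in $S$, so that $C_1\cap C_2=Z_0$.

A normal subgroup not contained in $C_1$ fails to centralize $N_2$, so its image contains $N_2$. Since $N_2$ is perfect, the same is true of the commutator of two such subgroups, and hence of their intersection. So if an intersection of normal subgroups lies in $C_1$, then one of them does. The same holds for $C_2$.

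If $K_U\not\le Z_0$, then $K_US'=S$ and we are done. Otherwise, extend $s$ to $\tilde s\in\mathcal S(U\cup U_0)$, and choose $h\in S'$ agreeing with $\tilde s$ on $U_0$.

For each $a\in\{1,2\}$ there are $i\in U$ and $j\in U_0$ with $K_{\{i\}},K_{\{j\}}\le C_a$. Since $\{i,j\}$ is a scope, some $g'\in S$ agrees with $\tilde s$ on $i$ and $j$. Then $g\equiv g'\equiv h\pmod{C_a}$. It follows that $g\equiv h\pmod{Z_0}$, so $g\in S'$.

**Case 2: $N_1=N_2$.** This group is an abelian $p$-group for a prime $p\le c$. Take $P$ and $\rho$ from Lemma 5.3. By compatibility, $\rho$ acts coordinatewise, through maps $S|_{\{i\}}\to P|_{\{i\}}$. Embed each $P|_{\{i\}}$ in $\Delta_i$.

Put $Q_{U_0}=P|_{U_0}\cap S'|_{U_0}$, and put $Q_W=P|_W$ for every other scope $W$. By admissibility, the group $Q$ of Proposition 5.2 lies in $S'$. Also $\rho$ maps $\mathcal S(W)$ into $Q_W$ for every scope $W$. For $W=U_0$ this uses $\rho(S')\subseteq S'$.

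Suppose $s\notin S'|_U$. Since $g\in\rho(g)S'$, we have $\rho(s)\notin Q|_U$. Take the identity $f=\sum_j\nu_j\varphi_j$ of Proposition 5.2 for $\pi=\rho(s)$. Take also a solution $x$ of (1) over $\mathbb F_p$ with $x_s\ne0$.

For a function $\Phi$ on $\prod_iS|_{\{i\}}$ that depends only on a set $I$ with $|V_I|\le k$, define
$$\mathbb E[\Phi]=\sum_{\tau\in\mathcal S(I)}x_\tau\Phi(\tau).$$
By (1), this does not depend on the choice of $I$. It extends linearly to sums of such functions. To see this, fix a base value in each coordinate. The products of indicators of non-base values form a basis of all functions, and a function of $I$ uses only basis elements supported in $I$.

Let $\mathbf 1_s$ be the indicator that $\tau|_U=s$. Each function $\mathbf 1_s\cdot((\nu_j\varphi_j)\circ\rho)$ depends on classes with at most $2b+c^3\le k$ vertices in total. It vanishes on every map in $\mathcal S$ defined on those classes, because $\rho(\mathcal S(W_j))\subseteq Q_{W_j}$. Therefore
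$$0=\mathbb E[\mathbf 1_s\cdot(f\circ\rho)]=x_s\,f(\rho(s))\ne0.$$
This contradiction completes the proof of Lemma 3.3. ∎

## 6 Every graph reduces to small color classes

We prove Lemma 3.4. Let $\mathcal S$ be a level-$k$ family for $X,Y$.

**Individualization.** For $A\subseteq V(X)$, let $\Pi(A)$ be the partition given by color refinement after each vertex of $A$ receives its own color. Let
$$\Phi(A)=\sum_{u}\log|\text{the part of }\Pi(A)\text{ containing }u|.$$
Then $0\le\Phi(A)\le n\log n$. Starting from the empty set, add a vertex to $A$ whenever doing so lowers $\Phi$ by at least $\beta$. We stop with $|A|\le(n\log n)/\beta$.

For a vertex $v$, let $D(v)$ be the set of vertices whose part in $\Pi(A\cup\{v\})$ is at most half as large as their part in $\Pi(A)$. By the stopping rule, $|D(v)|<\beta$.

Choose $\alpha\in\mathcal S$ with domain $A$. Put $k'=k-|A|$ and
$$\mathcal S'=\{\sigma:|\sigma|\le k',\ \sigma\cup\alpha\in\mathcal S\}.$$
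This is a level-$k'$ family for the graphs with $A$ and $\alpha(A)$ individualized. For (c), use $x'_\tau=x_{\tau\cup\alpha}$.

By (a), (b) and induction on the number of rounds, all maps in $\mathcal S'$ preserve the colors produced by color refinement. Recolor both graphs with these colors. Corresponding classes have equal sizes and equal degrees into corresponding classes.

For each pair of classes, possibly equal, with edge density above $1/2$, complement the edges between them in both graphs. This changes neither the partial isomorphisms nor the equitability of the partitions above. Now a vertex $v$ is adjacent to at most half of each class, and its neighborhood is a union of parts of $\Pi(A\cup\{v\})$. So its neighbors lie in $D(v)$, and all degrees in $X$ are less than $\beta$.

Call a class *small* if it has at most $c=2\beta^2$ vertices, and *large* otherwise.

**Claim 6.1.** *Every component of the subgraph of $X$ induced on the large classes has fewer than $\beta$ vertices.*

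*Proof.* We show that the component of $v$ lies in $D(v)$. Certainly $v\in D(v)$. Let $u\in D(v)$, and let $Q$ be its part in $\Pi(A\cup\{v\})$. Then $Q\subseteq D(v)$, so fewer than $\beta^2$ vertices have a neighbor in $Q$. By equitability, these vertices form a union of parts of $\Pi(A\cup\{v\})$. Hence every neighbor of $u$ in a large class lies in $D(v)$. ∎

**Clusters.** Join two large classes if there is an edge between them. A *cluster* $Z$ is the union of the classes in a component of this auxiliary graph. Let $B$ be the union of the small classes adjacent to $Z$. Write $Z',B'$ for the corresponding sets in $Y$.

By equitability, a component $K$ of $X[Z]$ meets every class of $Z$. It therefore has a neighbor in every class of $B$. Since $K$ has fewer than $\beta^2$ neighbors, $|B|\le b:=2\beta^4$.

**Claim 6.2.** *Every $\sigma\in\mathcal S'$ with domain $B$ extends to an isomorphism $X[B\cup Z]\to Y[B'\cup Z']$.*

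*Proof.* Let $f$ be the bijection that (b) provides for $\sigma$. Let $u\in Z$ lie in the component $K$. Since $k'\ge b+\beta$, we can extend $\sigma\cup\{u\to f(u)\}$ to a map $\tau\in\mathcal S'$ with domain $B\cup K$.

Corresponding vertices have equal degrees into $Z$ and $Z'$. So $\tau(K)$ is the whole component of $f(u)$ in $Y[Z']$.

Classify the components of $X[Z]$ and $Y[Z']$ by their isomorphism types over $B$, identifying $B$ with $B'$ through $\sigma$. We have shown that the bijection $f:Z\to Z'$ preserves the type of the component of each vertex. Each type therefore has equally many vertices, and so equally many components, on the two sides. Matching the components extends $\sigma$. ∎

Since $k'\ge8\beta^6+4\beta^4=c^3+2b$, Lemma 3.3 applies to $\mathcal S'$ and the small classes. The resulting map $g$ is an isomorphism on every pair of small classes, and hence on their union.

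For each cluster, the restrictions to $B$ of the isomorphisms $X[B\cup Z]\to Y[B'\cup Z']$ form a coset. By Claim 6.2 this coset contains every map in $\mathcal S'$ with domain $B$. So it contains the restriction of $g$ to $B$, and $g$ extends over $Z$. (If $B$ is empty, Claim 6.2 gives the extension directly.)

No edges join different clusters, so these extensions combine into an isomorphism $X\to Y$. ∎

## A The game simulates the field hierarchy

We prove Lemma 3.5, which is a multi-prime analogue of the simulation in [14].

Let $\mathcal S$ be the set of Duplicator's winning positions of size at most $k$ in the game with $3k$ pebbles. Removing pebbles cannot hurt Duplicator, so (a) holds.

From a position $\sigma\in\mathcal S$, let Spoiler name $p$ and $2m\le2k$ free pairs, and consider a winning answer with matrix $S$. Any tuple of a block $P$ and any tuple of $f(P)$ must together extend $\sigma$ to a partial isomorphism. So every relation defined by equalities among coordinates and pebbled vertices is a union of blocks, and $S$ intertwines its versions in $X$ and $Y$.

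In particular, the blocks contained in the diagonal give partitions of $V(X)^m$ and $V(Y)^m$. Corresponding parts have equal size, since their diagonal matrices are similar. We have $S(\bar u,\bar v)=0$ unless $\bar u$ and $\bar v$ lie in corresponding parts. When they do, $\sigma\cup(\bar u\to\bar v)$ is a winning position. Taking $m=1$ gives (b).

For (c), take $m=k$. We may assume that $\sigma$ contains a pair $u_0\to v_0$, because a solution that we construct for a nonempty $\sigma$ will also have $x_\emptyset\neq0$. For $\phi:[k]\to\{0,\dots,k\}$, write $\bar u\phi=(u_{\phi(1)},\dots,u_{\phi(k)})$, and similarly for $\bar v$. Intertwining the relation $\{(\bar u,\bar u\phi)\}$ gives
$$S(\bar u\phi,\bar v')=\sum_{\bar v:\ \bar v\phi=\bar v'}S(\bar u,\bar v).$$

Define $x_\tau=S(\bar u,\bar v)$, where $\bar u\to\bar v$ lists the pairs of $\tau$ and is padded with copies of $u_0\to v_0$. The displayed identity shows that $x_\tau$ does not depend on the order of the list, and that (1) holds. Moreover, $x_\tau\ne0$ implies that $\sigma\cup\tau$ is winning, so $\tau\in\mathcal S$.

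The row of $S$ indexed by $(u_0,\dots,u_0)$ has $x_\emptyset$ as its only possible nonzero entry. Since $S$ is invertible, $x_\emptyset\ne0$. Finally, $\sigma$ is the only map with its domain on which $x$ can be nonzero. So (1) gives $x_\sigma=x_\emptyset\neq0$. ∎
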